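\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title{On nonvariational eigenvalues of the $p$-Laplacian on a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension $N\ge2$ and for all sufficiently large $p$, the Ljusternik--Schnirelman eigenvalues do not exhaust the Dirichlet spectrum of the $p$-Laplacian on a ball. At least $c\sqrt p$ distinct eigenvalues lie below a level under which the number of variational eigenvalues is bounded independently of $p$. On the disk, at least $c\sqrt p$ eigenvalues lie strictly between the sixth and the seventh variational eigenvalues, and the second radial eigenvalue is one of them. The results hold for the Krasnosel'skii genus, for the cohomological index and for the minimax over odd images of spheres.
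\end{abstract}

\section{Introduction}

Let $B_1$ be the open unit ball in $\mathbb R^N$, $N\ge2$. This article is concerned with the problem
\begin{equation}\label{D}
\left\{
\begin{aligned}
-\Delta_p u&=\lambda|u|^{p-2}u &&\text{in } B_1,\\
u&=0 &&\text{on }\partial B_1,
\end{aligned}
\right.
\end{equation}
whose eigenvalues are the critical values of the quotient $R(u):=\|\nabla u\|_p^p/\|u\|_p^p$ on the set $\mathcal S:=\{u\in W_0^{1,p}(B_1):\|u\|_p=1\}$. Since $R$ is even, infinitely many eigenvalues are given by minimax formulas. Two standard choices are
\[
\underline\lambda_n(p):=\inf_{\mathcal A}\max_{u\in\mathcal A}R(u),
\qquad
\overline\lambda_n(p):=\inf_h\max_{\xi\in\mathbb S^{n-1}}R(h(\xi)).
\]
Here $\mathcal A$ runs over the compact symmetric subsets of $\mathcal S$ of Krasnosel'skii genus at least $n$ \cite{GP}, and $h$ runs over the odd continuous maps from the unit sphere $\mathbb S^{n-1}\subset\mathbb R^n$ to $\mathcal S$ \cite{DR}. We call a nondecreasing sequence of eigenvalues $\{\lambda_n(p)\}$ \textit{variational} if
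\[
\underline\lambda_n(p)\le\lambda_n(p)\le\overline\lambda_n(p)\quad\text{for all } n\in\mathbb N.
\]
This covers both sequences above and the one defined by the cohomological index \cite{Per}.

Whether such a sequence contains all eigenvalues is an old question. For the problem \eqref{D} it is the starting point of Bobkov and Dr\'abek \cite{BD}, who compare the variational eigenvalues with the radial eigenvalues $\mu_k(p)$ and with the eigenvalues $\tau_k(p)$ obtained in \cite{ADS} by reflections from wedges of angle $\pi/k$. In particular, they prove that $\overline\lambda_k(p)<\mu_k(p)$ for $k\ge2$. This leaves open whether $\mu_k(p)$ is a variational eigenvalue with a larger index, as it is for $p=2$.

Nonvariational eigenvalues were first found by Binding and Rynne \cite{BR} in problems with weights or potentials. For the pure Dirichlet problem, the first examples are due to Bobkov \cite{Bob}; they concern rectangles close to a square and $p>2$ close to $2$. Fern\'andez Bonder, Pinasco and Salort \cite{FPS} found further examples in certain boxes and their perturbations, again for $p$ close to $2$. For every compact set of exponents contained in $(1,2)$ or in $(2,+\infty)$, Fern\'andez Bonder and Pinasco \cite{FP} constructed a suitable domain from weakly connected cubes. In all these Dirichlet examples the new eigenvalue arises from the splitting of a multiple eigenvalue. On the disk the known result points in the opposite direction: by \cite[Corollary 4.1]{FPS}, all eigenvalues below a prescribed level are variational provided $p$ is close enough to $2$.

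We show that the answer for the ball is negative in every dimension as soon as $p$ is large. Write $x=(y,z)\in\mathbb R^2\times\mathbb R^{N-2}$, $y=\rho(\cos\theta,\sin\theta)$, $s=|z|$; the variables $z$ and $s$ are absent if $N=2$. For $k\in\mathbb N$, let $X_k$ consist of the functions $u=u(\rho,\theta,s)$ in $W_0^{1,p}(B_1)$ which are even and $2\pi/k$-periodic in $\theta$. Let $X_\infty$ consist of those which do not depend on $\theta$. With $u^\pm:=\max\{\pm u,0\}$, put
\begin{equation}\label{beta}
\beta_k(p):=\inf\big\{\max\{R(u^+),R(u^-)\}:\ u\in X_k,\ u^\pm\not\equiv0\big\},\qquad k\in\mathbb N\cup\{\infty\}.
\end{equation}
Each $\beta_k(p)$ is an eigenvalue of \eqref{D}, see Lemma \ref{lem:beta} below.

\begin{theorem}\label{Th1}
For any $N\ge2$ there exist $p_0>2$, $c_0\in(0,1)$ and $n_0\in\mathbb N$ such that for all $p\ge p_0$,
\[
\beta_1(p)<\beta_2(p)<\dots<\beta_{\lfloor c_0\sqrt p\rfloor}(p)<\beta_\infty(p)<4^p<\underline\lambda_{n_0}(p).
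\]
Consequently, every variational sequence misses at least $c_0\sqrt p-n_0$ distinct eigenvalues of \eqref{D} in the interval $(0,4^p)$.
\end{theorem}

Thus, a single domain has nonvariational eigenvalues for a whole half-line of exponents. Moreover, the proportion of variational eigenvalues among the eigenvalues below $4^p$ tends to zero as $p\to+\infty$.

Theorem \ref{Th1} does not say which eigenvalues are missed. \textit{In the planar case} we can identify them and locate them in the variational sequence. Note that $\beta_\infty(p)=\mu_2(p)$ if $N=2$.

\begin{theorem}\label{Th2}
Let $N=2$. There exist $p_1>2$ and $k_0\in\mathbb N$ such that, for all $p\ge p_1$ and every variational sequence,
\[
\lambda_6(p)<\beta_{k_0}(p)<\beta_{k_0+1}(p)<\dots<\beta_{\lfloor c_0\sqrt p\rfloor}(p)<\mu_2(p)<\lambda_7(p).
\]
In particular, the second radial eigenvalue of the disk belongs to no variational sequence.
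\end{theorem}

This should be compared with the equality $\lambda_6(2)=\mu_2(2)$. The curve $p\mapsto\mu_2(p)$ is variational near $p=2$ by \cite{FPS}, and it ceases to be so for large $p$. Theorem \ref{Th2} rests on the following estimates. They separate the eigenvalues in question by powers of $p$, which are lost in the usual limit of $\lambda^{1/p}$.

\begin{proposition}\label{prop:asym}
Let $N=2$. There exist constants $c,C>0$ such that for all sufficiently large $p$ the following assertions hold:
\begin{itemize}
\item[\normalfont(i)] $c\,3^pp^{7/6}k^{1/3}\le\beta_k(p)\le C\,3^pp^{7/6}k^{1/3}$ whenever $4\le k\le\sqrt p$;
\item[\normalfont(ii)] $c\,3^pp^{4/3}\le\mu_2(p)\le C\,3^pp^{4/3}$;
\item[\normalfont(iii)] $\overline\lambda_6(p)\le C\,3^pp^{7/6}$;
\item[\normalfont(iv)] $\underline\lambda_7(p)\ge c\,3^pp^{3/2}$.
\end{itemize}
\end{proposition}

The mechanism behind these results is as follows. For large $p$, one of the two signs of an eigenfunction corresponding to $\beta_\infty(p)$ concentrates along a circle. If the nodal set is bent with angular frequency $k$, then this part can move its mass to the places where it has more room. The gain is of relative order $p^2$, while the angular derivatives cost only $pk^2$. Hence the circular symmetry is broken in about $\sqrt p$ different ways. The number of variational eigenvalues, on the other hand, is controlled by a Poincar\'e inequality which is uniform in $p$.

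Let us indicate the origin of the tools. Comparing minimization levels in classes with $k$-fold symmetry goes back to Coffman \cite{Cof} and Li \cite{Li}. For nodal solutions of the Lane--Emden problem on a disk this approach was developed by Gladiali and Ianni \cite{GI}. The geometric description of the limit $p\to+\infty$ comes from \cite{JLM,JL}, and limits of normalized energy densities were studied in \cite{CDJ}. Upper bounds for variational eigenvalues of the ball by means of odd maps of spheres were obtained in \cite{ABP}.

\begin{remark}
The thresholds $p_0$ and $p_1$ come from compactness arguments and are not explicit. We do not settle the question for the ball for every $p\ne2$. Neither do we prove that infinitely many eigenvalues are missed for a fixed $p$.
\end{remark}

\section{Preliminaries}

From now on $p>\max\{N,4\}$. Functions from $W_0^{1,p}(B_1)$ are extended by zero, and so they are continuous on $\mathbb R^N$. We usually omit the dependence of eigenvalues on $p$, as well as the index of a sequence of exponents. The first lemma is standard, cf.\ \cite{JLM}.

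\begin{lemma}\label{lem:limit}
Let $u_p\in\mathcal S$ satisfy $\limsup R(u_p)^{1/p}\le\Lambda<+\infty$ along a sequence $p\to+\infty$. Then, up to a subsequence, $u_p$ converges uniformly to a $\Lambda$-Lipschitz function $u_\infty$ which vanishes outside $B_1$, and $\max|u_\infty|=1$. Any weak limit of the measures $|u_p|^p\,dx$ or $|u_p|^{p-1}dx$ is a probability measure supported in $\{|u_\infty|=1\}$.
\end{lemma}
\begin{proof}
By H\"older's inequality, $\limsup\|\nabla u_p\|_q\le\Lambda|B_1|^{1/q}$ for any fixed $q>N$. Morrey's embedding and a diagonal argument give the uniform convergence, and letting $q\to+\infty$ gives the Lipschitz bound. The normalization $\|u_p\|_p=1$ forces $\max|u_\infty|=1$. Both densities tend to zero uniformly on compact subsets of $\{|u_\infty|<1\}$. Finally, $\|u_p\|_\infty^{-1}\le\int|u_p|^{p-1}dx\le|B_1|^{1/p}$.
\end{proof}

\begin{lemma}\label{lem:count}
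There exists $n_0=n_0(N)$ such that $\underline\lambda_{n_0}\ge2^{-N}5^p$.
\end{lemma}
\begin{proof}
Cover $B_1$ by $n_0-1$ nonoverlapping cubes of diameter $1/5$. Every set of genus at least $n_0$ contains a function $u$ with zero mean on each of these cubes. For any such cube $Q$, Jensen's inequality yields
\[
\int_Q|u|^p\,dx\le\frac{5^{-p}}{|Q|}\int_0^1\!\!\int_Q\!\int_Q|\nabla u(tx+(1-t)x')|^p\,dx\,dx'\,dt\le2^N5^{-p}\int_Q|\nabla u|^p\,dx.
\]
In the last step we changed the variable $x$ for $t\ge1/2$ and the variable $x'$ for $t<1/2$. It remains to sum over the cubes.
\end{proof}

The space $X_k$ is the space of invariant functions of a compact group $G_k\subset O(N)$. It is the product of $O(N-2)$ with a dihedral group if $k\in\mathbb N$, and with $O(2)$ if $k=\infty$.

\begin{lemma}\label{lem:beta}
Let $k\in\mathbb N\cup\{\infty\}$. Then $\beta_k$ is an eigenvalue of \eqref{D} with a sign-changing eigenfunction in $X_k$. Moreover, if $v\in X_k$, $v^\pm\not\equiv0$ and $R(v^\pm)\le\beta_k$, then $R(v^+)=R(v^-)=\beta_k$.
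\end{lemma}
\begin{proof}
Define $\ell$ in the same way as $\overline\lambda_2$, but with maps $h$ taking values in $\mathcal S\cap X_k$. The restriction of $R$ to $\mathcal S\cap X_k$ is even, of class $C^1$, and satisfies the Palais--Smale condition. Hence $\ell$ is its critical value, by the minimax argument of \cite{DR}. Averaging test functions over $G_k$, we see that a corresponding critical point $u$ solves \eqref{D}.

Recall that $\overline\lambda_2>\overline\lambda_1$ and that only the first eigenfunctions have a constant sign \cite{AT,Lind}. Since $\ell\ge\overline\lambda_2$, the function $u$ changes sign. Testing \eqref{D} with $u^\pm$ gives $R(u^\pm)=\ell$, so $\beta_k\le\ell$. Conversely, for any $v$ admissible in \eqref{beta}, the normalized loop $\xi_1v^++\xi_2v^-$, $\xi\in\mathbb S^1$, shows that $\ell\le\max\{R(v^+),R(v^-)\}$. Thus $\ell=\beta_k$.

To prove the second assertion, put $J(w):=\|\nabla w\|_p^p-\beta_k\|w\|_p^p$, $a:=v^+$ and $b:=v^-$. Suppose, without loss of generality, that $J(a)<0$. Then $J(b)=0$ by \eqref{beta}. There exists a nonnegative $\phi\in C_0^\infty(B_1)$ with $\langle J'(b),\phi\rangle<0$. Indeed, otherwise $b$ would be a nontrivial nonnegative $p$-superharmonic function, and so $b>0$ in $B_1$, which is impossible. After averaging, we may assume that $\phi\in X_k$.

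Fix $\sigma>0$ so small that $J((a-\sigma\phi)^+)<0$, and consider $w:=\delta(a-\sigma\phi)-b$ with $\delta>0$. We have
\[
w^+=\delta(a-\sigma\phi)^+,\qquad w^-=b+\delta(\sigma\phi-a)^+.
\]
Since $a=0$ on $\{b>0\}$, we get $J(w^-)=\delta\sigma\langle J'(b),\phi\rangle+o(\delta)$ as $\delta\to0$. Therefore $J(w^\pm)<0$ for small $\delta$, which contradicts \eqref{beta}.
\end{proof}

If $N=2$, then Lemma \ref{lem:beta} shows that $\beta_\infty$ is the least radial eigenvalue with a sign-changing eigenfunction, that is, $\beta_\infty=\mu_2$. In any dimension, $X_\infty\subset X_k$ gives $\beta_k\le\beta_\infty$.

\begin{lemma}\label{lem:monot}
If $k\in\mathbb N$ and $\beta_{k+1}<\beta_\infty$, then $\beta_k<\beta_{k+1}$.
\end{lemma}
\begin{proof}
Let $u\in X_{k+1}$ be an eigenfunction corresponding to $\beta_{k+1}$. By assumption, $\partial_\theta u\not\equiv0$. The function $v(\rho,\theta,s):=u(\rho,\frac{k}{k+1}\theta,s)$ belongs to $X_k$. This change of variables preserves the $L^p$-norms of the positive and negative parts, and it multiplies the angular derivative by $\frac k{k+1}$. Hence $R(v^\pm)\le\beta_{k+1}$, and at least one of these inequalities is strict. If $\beta_k\ge\beta_{k+1}$, this contradicts Lemma \ref{lem:beta}.
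\end{proof}

Finally, we need a Morrey inequality with the correct power of $p$. For $x,x'\in\mathbb R^2$, let $Q(x,x')$ be the rhombus with the diagonal $[x,x']$ whose other diagonal has length $|x-x'|/\sqrt p$.

\begin{lemma}\label{lem:morrey}
There exists an absolute constant $C_*$ such that for any $v\in W^{1,p}(\mathbb R^2)$ and any $x,x'$ with $|x-x'|\ge1/10$,
\[
|v(x)-v(x')|^p\le C_*\sqrt p\,|x-x'|^p\int_{Q(x,x')}|\nabla v|^p.
\]
\end{lemma}
\begin{proof}
By density, we may assume that $v$ is smooth. Put $l:=|x-x'|/2$. Let $I$ be the short diagonal, so that $|I|=2l/\sqrt p$, and let $\bar v$ be the mean value of $v$ on $I$. The Jacobian of the map $(\tau,\zeta)\mapsto x+\tau(\zeta-x)$ on $(0,1)\times I$ equals $\tau l$. By H\"older's inequality,
\begin{align*}
|v(x)-\bar v|&\le\frac{l\sqrt{1+1/p}}{|I|}\int_I\int_0^1|\nabla v(x+\tau(\zeta-x))|\,d\tau\,d\zeta\\
&\le l\sqrt{1+1/p}\,\Big(\int_0^1\tau^{-\frac1{p-1}}d\tau\Big)^{1-\frac1p}\Big(\frac{\sqrt p}{2l^2}\int_{Q(x,x')}|\nabla v|^p\Big)^{\frac1p}.
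\end{align*}
The same bound holds for $|v(x')-\bar v|$. Add the two bounds and note that $(1+1/p)^{p/2}$ and $\big(\frac{p-1}{p-2}\big)^{p-1}$ are bounded for $p>4$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{Th1}}

Introduce a number $r_*$ and two $G_\infty$-orbits by
\begin{align*}
&r_*:=\tfrac13, &&E:=\{\rho=1-r_*\}, &&E':=\{0\} &&\text{if } N=2,\\
&r_*:=\sqrt2-1, &&E:=\{\rho=1-r_*,\ s=0\}, &&E':=\{\rho=0,\ s=1-r_*\} &&\text{if } N\ge3.
\end{align*}
In both cases $\dist(E,E')=2r_*$. Using $(r_*-\dist(x,E))^+-(r_*-\dist(x,E'))^+$ in \eqref{beta}, we get
\begin{equation}\label{eq:limsup}
\limsup_{p\to+\infty}\beta_\infty^{1/p}\le1/r_*\le3.
\end{equation}
In view of \eqref{eq:limsup} and Lemmas \ref{lem:count} and \ref{lem:monot}, it is enough to find $c_0=c_0(N)\in(0,1)$ such that
\begin{equation}\label{eq:break}
\beta_k<\beta_\infty\quad\text{for all } 1\le k\le c_0\sqrt p \text{ and all sufficiently large } p.
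\end{equation}
We take arbitrary sequences $p\to+\infty$ and $k=k(p)\le c_0\sqrt p$, and prove that $\beta_k<\beta_\infty$ along a subsequence. The constant $c_0$, chosen at the end, will not depend on these sequences, and so \eqref{eq:break} will follow.

Write $\beta:=\beta_\infty$. Let $u\in X_\infty$ be a corresponding eigenfunction, and put $a:=u^+/\|u^+\|_p$ and $b:=u^-/\|u^-\|_p$.

\smallskip
\textit{Step 1. The limit configuration.} Up to a subsequence, $\beta^{1/p}\to\Lambda\le1/r_*$, and $a$, $b$ converge uniformly to functions $a_\infty$, $b_\infty$ as in Lemma \ref{lem:limit}. These limits are $G_\infty$-invariant and $a_\infty b_\infty=0$. If $a_\infty(P)=b_\infty(P')=1$, then
\[
|P|,\,|P'|\le1-1/\Lambda\le1-r_*,\qquad \dist(G_\infty P,G_\infty P')\ge2/\Lambda\ge2r_*.
\]
The distance between two orbits is the Euclidean distance in the variables $(\rho,s)$. In these variables the ball of radius $1-r_*$ is a segment if $N=2$ and a quarter of a disk if $N\ge3$. Its diameter equals $2r_*$ and is attained only by the pair $E$, $E'$. Therefore, after a possible change of the sign of $u$,
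\[
\Lambda=1/r_*,\qquad\{a_\infty=1\}=E,\qquad\{b_\infty=1\}=E'.
\]

\textit{Step 2. Location of the energy.} Consider the probability measures $\omega:=\beta^{-1}|\nabla a|^p\,dx$ and $\omega':=\beta^{-1}|\nabla b|^p\,dx$. For $\delta\in[0,1)$, put $T_\delta:=\{\dist(x,E)\le(1-\delta)r_*\}$, and define $T'_\delta$ in the same way with $E'$. We claim that
\begin{equation}\label{eq:conc}
\liminf\omega(T_\delta)\ge1-\delta,\qquad\liminf\omega'(T'_\delta)\ge1-\delta\qquad\text{for any }\delta\in(0,1).
\end{equation}
Since $a_\infty\ge\delta$ on $T_\delta$, we have $u>0$ there for large $p$. Testing \eqref{D} with $\phi:=(1-\delta-\dist(x,E)/r_*)^+$, we obtain
\[
\beta\int a^{p-1}\phi\,dx=\int|\nabla a|^{p-2}\nabla a\cdot\nabla\phi\,dx\le\big(\beta\,\omega(T_\delta)\big)^{1-1/p}\,r_*^{-1}|B_1|^{1/p}.
\]
Here $\int a^{p-1}\phi\,dx\to1-\delta$ by Lemma \ref{lem:limit}, and $r_*\beta^{1/p}\to1$. This proves the first inequality in \eqref{eq:conc}, and the second one is proved in the same way. In particular, $\omega(T_0)\to1$ and $\omega'(T'_0)\to1$.

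\smallskip
\textit{Step 3. Two vector fields.} Let $h(t):=((t-r_*/4)^+)^4$ and $H:=h\big(\sqrt{(\rho-1)^2+s^2}\,\big)$, where $s=0$ if $N=2$. The set $T_0$ meets $\partial B_1$ only along the circle $\{\rho=1,\ s=0\}$, near which $H$ vanishes. Also, $\rho\ge1-2r_*>1/10$ on $T_0$. Hence $T_0\cap\supp H$ is a compact subset of $B_1\setminus\{\rho=0\}$. Choose a $G_\infty$-invariant function $\zeta\in C_0^\infty(B_1\setminus\{\rho=0\})$ equal to $1$ near this set, and put $V:=\zeta\nabla H$.

As a function of $(\rho,s)$, $H$ is convex, and its Hessian is positive definite on $T_{1/2}$. Therefore, there exists $\gamma>0$ such that, for all $\xi$ in the span of $\nabla\rho$ and $\nabla s$,
\begin{equation}\label{eq:V}
DV\xi\cdot\xi\ge0\ \text{ on } T_0,\qquad DV\xi\cdot\xi\ge\gamma|\xi|^2\ \text{ on } T_{1/2}.
\end{equation}
Similarly, after decreasing $\gamma$, there is a $G_\infty$-equivariant field $V'\in C_0^1(B_1;\mathbb R^N)$ which satisfies \eqref{eq:V} with $T'_0$ and $T'_{1/2}$. If $N\ge3$, we interchange the roles of $\rho$ and $s$ in the above construction. If $N=2$, we take $V'=x$ near $T'_0$.

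For $w\in\{a,b\}$, put
\[
q_w:=\frac{DV\nabla w\cdot\nabla w}{|\nabla w|^2},\qquad q'_w:=\frac{DV'\nabla w\cdot\nabla w}{|\nabla w|^2},
\]
with the value $0$ where $\nabla w=0$. These functions are bounded in absolute value by some $C_1=C_1(N)$. By \eqref{eq:conc} and \eqref{eq:V},
\begin{equation}\label{eq:force}
\liminf\int q_a\,d\omega\ge\gamma/2,\qquad\liminf\int q'_b\,d\omega'\ge\gamma/2.
\end{equation}

\textit{Step 4. Bending the nodal set.} Fix a smooth function $\chi=\chi(\rho)$ with values in $[0,1]$, vanishing near $\rho=0$ and equal to $1$ for $\rho\ge1/10$. Let $K,M>0$ be constants to be chosen, and set
\[
W:=\cos(k\theta)V,\qquad m:=M\chi\cos(k\theta),\qquad\Phi_\varepsilon(x):=x+\varepsilon W(x)+\varepsilon^2KpV'(x).
\]
For fixed $p$ and small $\varepsilon$, the map $\Phi_\varepsilon$ is a diffeomorphism of $B_1$ which is the identity near $\partial B_1$ and commutes with $G_k$. Define $a_\varepsilon$ and $b_\varepsilon$ by
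\[
a_\varepsilon\circ\Phi_\varepsilon=(1+\varepsilon m)a,\qquad b_\varepsilon\circ\Phi_\varepsilon=b.
\]
They are nonnegative elements of $X_k$ with $a_\varepsilon b_\varepsilon=0$. So it remains to show that the functional $J(w):=\|\nabla w\|_p^p-\beta\|w\|_p^p$ is negative at both of them.

A change of variables gives
\[
J(a_\varepsilon)=\int_{B_1}\big(|\xi_\varepsilon|^p-\beta a^p(1+\varepsilon m)^p\big)\det D\Phi_\varepsilon\,dx,\qquad\xi_\varepsilon:=(D\Phi_\varepsilon)^{-T}\nabla\big((1+\varepsilon m)a\big).
\]
Since $p>2$, this is a $C^2$-function of $\varepsilon$. With $A:=(DW)^T$, we have $\xi_\varepsilon=\nabla a+\varepsilon\xi_1+\varepsilon^2\xi_2+\dots$ and $\det D\Phi_\varepsilon=1+\varepsilon d_1+\varepsilon^2d_2+\dots$, where
\begin{align*}
\xi_1&=m\nabla a+a\nabla m-A\nabla a,\\
\xi_2&=-A(m\nabla a+a\nabla m)+A^2\nabla a-Kp\,(DV')^T\nabla a.
\end{align*}
Both $\nabla a$ and $V$ are orthogonal to $\nabla\theta$. Consequently,
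\begin{equation}\label{eq:first}
\nabla a\cdot\xi_1=\cos(k\theta)\big[(M\chi-q_a)|\nabla a|^2+Ma\nabla\chi\cdot\nabla a\big],\qquad d_1=\cos(k\theta)\operatorname{div}V.
\end{equation}
Thus, every first-order term is the product of $\cos(k\theta)$ and a function independent of $\theta$, and its integral vanishes. Since $J(a)=0$, we get $J(a_\varepsilon)=\varepsilon^2I_a+o(\varepsilon^2)$ as $\varepsilon\to0$, where
\begin{align*}
I_a={}&\int\Big(\frac{p(p-2)}2|\nabla a|^{p-4}(\nabla a\cdot\xi_1)^2-\frac{p(p-1)}2\beta a^pm^2\Big)dx\\
&+\int\Big(p|\nabla a|^{p-2}\big(\nabla a\cdot\xi_2+\tfrac12|\xi_1|^2+d_1\nabla a\cdot\xi_1\big)-p\beta a^pm\,d_1+(|\nabla a|^p-\beta a^p)\,d_2\Big)dx.
\end{align*}

Let us estimate $I_a$ as $p\to+\infty$. With constants $C$ depending only on $N$, $K$ and $M$,
\[
|\xi_1|\le Ck(|\nabla a|+a),\qquad\big|\xi_2+Kp(DV')^T\nabla a\big|\le Ck^2(|\nabla a|+a),\qquad|d_2|\le C(k^2+p).
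\]
Moreover, $\int|\nabla a|^{p-j}a^j\,dx\le\beta^{1-j/p}\le\beta$ for $j=0,1,2$. Hence the second integral in $I_a$ equals
\[
-Kp^2\beta\int q'_a\,d\omega+O(pk^2\beta).
\]
In the first integral we use \eqref{eq:first} and the fact that $\cos^2(k\theta)$ has mean value $1/2$. The terms containing $\nabla\chi$ are supported outside $T_0$, so they contribute $o(p^2\beta)$ by H\"older's inequality and Step 2. Since $\chi=1$ on $T_0$, Steps 1 and 2 also give $\int\chi^2a^p\,dx\to1$ and $\int(1-\chi)\,d\omega\to0$. Therefore, the first integral equals
\[
\frac{p^2\beta}4\Big(\int(M-q_a)^2\,d\omega-M^2+o(1)\Big).
\]
Using \eqref{eq:force}, we arrive at
\begin{equation}\label{eq:Ia}
\frac{I_a}{p^2\beta}\le\frac{C_1^2-\gamma M}4+KC_1+C_2\frac{k^2}p+o(1),
\end{equation}
where $C_2=C_2(N,K,M)$. The same calculation with $m=0$ gives $J(b_\varepsilon)=\varepsilon^2I_b+o(\varepsilon^2)$, where, after enlarging $C_2$,
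\begin{equation}\label{eq:Ib}
\frac{I_b}{p^2\beta}\le\frac{C_1^2}4-\frac{\gamma K}2+C_2\frac{k^2}p+o(1).
\end{equation}

Now choose $K$ such that the sum of the first two terms in \eqref{eq:Ib} is at most $-1$. Then choose $M$ such that the same holds in \eqref{eq:Ia}. Finally, choose $c_0\in(0,1)$ with $C_2c_0^2\le1/2$. All three constants depend only on $N$. For large $p$ we get $I_a<0$ and $I_b<0$. Thus, for small $\varepsilon>0$, using $a_\varepsilon-b_\varepsilon$ in \eqref{beta} gives $\beta_k<\beta_\infty$. This proves \eqref{eq:break} and the theorem. \qed

\subsection{Proof of Proposition \ref{prop:asym}}

Throughout this subsection $N=2$, $(\rho,\theta)$ are the polar coordinates, and $p$ is large. Unless otherwise stated, $c$ and $C$ are positive absolute constants. We denote by $\mathcal T$ the five-dimensional space of real trigonometric polynomials of degree at most two.

\smallskip
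\textit{Step 1. Upper bounds in \textup{(i)} and \textup{(ii)}.} For $1\le\kappa\le p$, put
\[
w:=(2+\kappa^{1/p})^{-1},\qquad t:=1-2w=\kappa^{1/p}w.
\]
Then $0.3\le w\le1/3\le t\le0.4$. Since $2+e^\tau\le3e^{\tau/3+\tau^2}$ for $\tau\ge0$, we have
\begin{equation}\label{eq:tw}
\kappa\,t^{-p}=w^{-p}\le C\,3^p\kappa^{1/3}.
\end{equation}
Let $4\le k\le\sqrt p$, $d(\theta):=\dist(\theta,\frac{2\pi}k\mathbb Z)$ and $g:=d^2/128$. Consider the Lipschitz functions
\begin{equation}\label{eq:ab}
a:=\big(t-(1-g)\rho\big)^+,\qquad b:=(1-g)\big(w-|\rho-t-w|-g\big)^+.
\end{equation}
If $a>0$, then $\rho<t/(1-g)\le t+g$. If $b>0$, then $t+g<\rho<1$. So $a,b\in X_k$ and $ab=0$.

Since $(g')^2=g/32$, and since $\rho\ge1/3$ and $w+1\le4/3$ on $\{b>0\}$, we have a.e.
\[
\max\{|\nabla a|^2,|\nabla b|^2\}\le(1-g)^2+16(g')^2\le1-g/2.
\]
Consequently,
\[
\max\{\|\nabla a\|_p^p,\|\nabla b\|_p^p\}\le\int_0^{2\pi}e^{-pg/4}\,d\theta\le Ckp^{-1/2}.
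\]
On the other hand, $a\ge(t-\rho)^+$, and so $\|a\|_p^p\ge c\,t^pp^{-2}$. Also $b^p\ge c\,w^p$ on the set
\begin{equation}\label{eq:peaks}
\{d(\theta)\le p^{-1/2},\ |\rho-t-w|\le1/p\},
\end{equation}
which consists of $k$ pieces, each of area at least $c\,p^{-3/2}$. Therefore,
\begin{equation}\label{eq:Rab}
R(a)\le Ckp^{3/2}t^{-p},\qquad R(b)\le Cp\,w^{-p}.
\end{equation}
Taking $\kappa=k\sqrt p$ and using \eqref{eq:tw}, we obtain the upper bound in (i).

If we put $g\equiv0$ in \eqref{eq:ab}, then $a$ and $b$ are radial and satisfy $R(a)\le Cp^2t^{-p}$ and $R(b)\le Cp\,w^{-p}$. The choice $\kappa=p$ gives the upper bound for $\mu_2=\beta_\infty$ in (ii).

\smallskip
\textit{Step 2. Proof of \textup{(iii)}.} Take $a$ and $b$ from \eqref{eq:ab} with $k=72$ and $\kappa=\sqrt p$. For $j=1,\dots,72$, put $\theta_j:=\pi j/36$, $P_j:=(t+w)(\cos\theta_j,\sin\theta_j)$ and
\[
b_j(x):=\min\big\{b(x),\ 0.9\,(0.4-|x-P_j|)^+\big\}.
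\]
Since $|P_j|\ge2/3$ and $\arcsin0.6<2\pi/9$, the function $b_j$ vanishes unless $\theta$ belongs to the arc $I_j:=[\theta_j-2\pi/9,\theta_j+2\pi/9]$.

Since $b\le1/3$, we have $b_j=b$ for $|x-P_j|\le0.02$. This disk contains one of the pieces of \eqref{eq:peaks}, so $\|b_j\|_p^p\ge c\,w^pp^{-3/2}$. Moreover, $\|\nabla b_j\|_p^p\le\|\nabla b\|_p^p+\pi(0.9)^p\le Cp^{-1/2}$. Together with \eqref{eq:tw} and \eqref{eq:Rab}, this gives
\begin{equation}\label{eq:pieces}
\max\{R(a),R(b_1),\dots,R(b_{72})\}\le C\,3^pp^{7/6}.
\end{equation}

For $(f,\sigma)\in\mathcal T\times\mathbb R\cong\mathbb R^6$, define
\[
c_j^\pm:=\Big(\min_{I_j}(\pm f)\Big)^+,\qquad U_\pm:=\Big(\sigma^\pm a^p+\sum_jc_j^\pm b_j^p\Big)^{1/p},\qquad U:=U_+-U_-.
\]
If $c_i^+>0$ and $c_j^->0$, then $I_i\cap I_j=\emptyset$. Also $ab_j=0$ for all $j$. Hence $U_+U_-=0$.

A nonzero $f\in\mathcal T$ has at most four zeros, so it does not vanish on some open arc of length $\pi/2$. Such an arc contains one of the arcs $I_j$. Thus $U\not\equiv0$ whenever $(f,\sigma)\ne0$.

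By H\"older's inequality (this is the convexity argument of \cite{BK}),
\begin{equation}\label{eq:hidden}
|\nabla U_\pm|^p\le\sigma^\pm|\nabla a|^p+\sum_jc_j^\pm|\nabla b_j|^p\quad\text{a.e.}
\end{equation}
So $R(U)$ does not exceed the left-hand side of \eqref{eq:pieces}.

The map $(f,\sigma)\mapsto U$ is odd. It is also continuous into $W_0^{1,p}(B_1)$, by dominated convergence. Indeed, along a convergent sequence of parameters, $\nabla U_\pm$ converges a.e.\ on the set where the limit function is positive. On the set where the limit function vanishes, the right-hand side of \eqref{eq:hidden} tends to zero a.e. Therefore, $U/\|U\|_p$ restricted to $\mathbb S^5$ is admissible in the definition of $\overline\lambda_6$, and (iii) follows.

\smallskip
\textit{Step 3. Lower bounds in \textup{(i)} and \textup{(ii)}.} Let $4\le k\le\sqrt p$, and let $u\in X_k$ be an eigenfunction corresponding to $\beta_k$. We now write $a:=u^+/\|u^+\|_p$, $b:=u^-/\|u^-\|_p$ and $t:=\dist(0,\{b>0\})$. We claim that for large $p$, uniformly in $k$, the sign of $u$ can be chosen so that
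\begin{equation}\label{eq:center}
0.3\le t\le0.4,\qquad\int_{|x|\le t/10}a^p\,dx\ge\frac12.
\end{equation}
Consider any sequences $p\to+\infty$ and $k=k(p)\ge4$. By \eqref{eq:limsup} and Lemma \ref{lem:limit}, $a$ and $b$ converge along a subsequence to $3$-Lipschitz functions with $a_\infty b_\infty=0$. Let $a_\infty(P)=b_\infty(P')=1$. For each $p$, move $P$ and $P'$ by elements of $G_k$ into the sector $0\le\theta\le\pi/k\le\pi/4$, and pass to the limit. We obtain two points in a sector of radius $2/3$ and angle $\pi/4$ whose distance is at least $2/3$. Hence one of $|P|$, $|P'|$ equals $0$, and the other equals $2/3$.

Up to a change of sign, we conclude that $\{a_\infty=1\}=\{0\}$ and $|P'|=2/3$. Then $a_\infty>0$ for $|x|<1/3$ and $b_\infty>0$ for $|x-P'|<1/3$. So $t\to1/3$, and \eqref{eq:center} follows from Lemma \ref{lem:limit}.

The function $b$ vanishes for $\rho\le t$. Recall that $\int_0^l|f|^p\le\frac{l^p}p\int_0^l|f'|^p$ if $f(0)=0$. Applying this on both halves of each radial segment $t\le\rho\le1$, we get
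\begin{equation}\label{eq:lowb}
\beta_k=R(b)\ge c\,p\Big(\frac2{1-t}\Big)^p.
\end{equation}

By continuity and symmetry, $a$ vanishes at $k$ equally spaced points $x_1,\dots,x_k$ of the circle $\rho=t$. Let $0<|x|\le t/10$. As $x'$ runs over this circle, the derivative of $\arg(x'-x)$ with respect to $\arg x'$ is at least $0.9/1.21$. So the directions of the vectors $x_j-x$ differ by more than $4/k\ge4/\sqrt p$. Consequently, the rhombi $Q(x,x_j)$ have disjoint interiors.

At least $k/5$ of the points $x_j$ make an angle of at most $\pi/3$ with $x$, and for these points $|x_j-x|\le t-|x|/4$. Summing the inequality of Lemma \ref{lem:morrey} over them, we get
\[
a(x)^p\le C\,\frac{\sqrt p}k\,\big(t-|x|/4\big)^p\beta_k.
\]
Integration over $|x|\le t/10$ and \eqref{eq:center} yield
\begin{equation}\label{eq:lowa}
\beta_k\ge c\,kp^{3/2}t^{-p}.
\end{equation}
Combining \eqref{eq:lowb}, \eqref{eq:lowa} and the inequality between the arithmetic and geometric means, we obtain
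\[
\beta_k^{1/p}=t\beta_k^{1/p}+(1-t)\beta_k^{1/p}\ge(c\,kp^{3/2})^{1/p}+2(c\,p)^{1/p}\ge3\big(c\,k^{1/3}p^{7/6}\big)^{1/p}.
\]
This is the lower bound in (i). The lower bound in (ii) follows from $\mu_2\ge\beta_{\lfloor\sqrt p\rfloor}$.

\smallskip
\textit{Step 4. Proof of \textup{(iv)}.} Every set of genus at least $7$ in $\mathcal S$ contains a function $u$ which satisfies the six odd conditions
\begin{equation}\label{eq:six}
\int|u|^{p-1}u\,dx=0,\qquad\int|u|^{p-1}u\,\rho f(\theta)\,dx=0\quad\text{for all } f\in\mathcal T.
\end{equation}
So it suffices to show that \eqref{eq:six} implies $R(u)\ge c\,3^pp^{3/2}$. Suppose, to the contrary, that along a sequence $p\to+\infty$ there are $u\in\mathcal S$ satisfying \eqref{eq:six} and
\begin{equation}\label{eq:contr}
R(u)=o(3^pp^{3/2}).
\end{equation}
By Lemma \ref{lem:limit}, we may assume that $u$ converges uniformly to a $3$-Lipschitz function $u_\infty$, and that $(u^\pm)^p\,dx$ converge weakly to measures $\nu^\pm$ supported in $\{u_\infty=\pm1\}$. Each of these measures has mass $1/2$. Their supports lie in $\{|x|\le2/3\}$, at a distance of at least $2/3$ from each other.

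We first show that $u$ concentrates on a regular hexagon. If $x\in\supp\nu^+$ and $x'\in\supp\nu^-$ are nonzero, then $|x-x'|\ge\max\{|x|,|x'|\}$. Hence the angle between $x$ and $x'$ is at least $\pi/3$, and equality is possible only if $|x|=|x'|=2/3$.

Let $S^\pm$ be the closure of the set of arguments of the nonzero points of $\supp\nu^\pm$. The sets $S^+$ and $S^-$ are not both empty, and they are separated by angles of at least $\pi/3$. So they alternate at most six times around the circle. If they alternated at most four times, there would be $f\in\mathcal T$ with $f>0$ on $S^+$ and $f<0$ on $S^-$. This contradicts the limit form $\int\rho f\,d\nu^+=\int\rho f\,d\nu^-$ of \eqref{eq:six}.

Thus there are exactly six alternations, and all six gaps equal $\pi/3$. It follows that the nonzero points of the two supports are the vertices of a regular hexagon inscribed in the circle $\rho=2/3$, with alternating signs. Let $D_1,\dots,D_6$ be the closed disks of radius $1/100$ centered at consecutive vertices. For large $p$, the function $u$ has constant and alternating signs in these disks. Since each vertex is an isolated point of one of the supports,
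\begin{equation}\label{eq:mass}
\liminf\min_j\int_{D_j}|u|^p\,dx>0.
\end{equation}

Next we use the rigidity of the hexagon to contradict \eqref{eq:mass}. Put $L:=(C_*\sqrt p\,R(u))^{1/p}$. By Lemma \ref{lem:morrey},
\begin{equation}\label{eq:lip}
|u(x)-u(x')|\le L|x-x'|\quad\text{whenever }|x-x'|\ge1/10.
\end{equation}
For each $p$, number the disks cyclically so that $\tau_*:=\max_{D_1}|u|$ is the smallest of the six maxima. Fix maximum points $x_j\in D_j$ of $|u|$ for $j=2,\dots,6$. Let $0<\tau\le\tau_*$, and let $x_1\in D_1$ be any point with $|u(x_1)|\ge\tau$. Write $q:=\tau/L$, $\delta:=1/3-q$ and $\rho_j:=|x_j|$, and let $\alpha_j$ be the angle between $x_j$ and $x_{j+1}$, where $x_7:=x_1$. Then $\sum_j\alpha_j=2\pi$, and \eqref{eq:lip} gives
\[
\rho_j\le1-q,\qquad|x_j-x_{j+1}|\ge2q.
\]
We claim that
\begin{equation}\label{eq:rigid}
\delta\ge0,\qquad|\rho_1-2/3|+|\alpha_1-\pi/3|\le C\delta.
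\end{equation}
This is trivial if $q\le0.3$, so assume that $q>0.3$. For radii in $[0.65,0.7]$ and for the angles $\alpha_j$ under consideration, the partial derivatives of $|x_j-x_{j+1}|$ with respect to $\rho_j$ and $\rho_{j+1}$ are at least $1/3$. Increasing both radii to $1-q$, we find that
\begin{equation}\label{eq:side}
2q\le2(1-q)\sin\frac{\alpha_j}2-\frac13(1-q-\rho_j).
\end{equation}
By concavity, $\sum_j\sin(\alpha_j/2)\le3$. Summing \eqref{eq:side} over $j$ therefore gives
\[
0\le\sum_j(1-q-\rho_j)\le54\delta.
\]
Hence $\delta\ge0$ and $|\rho_1-2/3|\le C\delta$. Moreover, \eqref{eq:side} shows that $\sin(\alpha_j/2)\ge q/(1-q)\ge1/2-C\delta$. So $\alpha_j\ge\pi/3-C\delta$ for all $j$. Since the angles add up to $2\pi$, we obtain \eqref{eq:rigid}.

The point $x_2$ is fixed, so \eqref{eq:rigid} confines $x_1$ to a set of area at most $C\delta^2$. It also shows that $\tau_*\le L/3$. By the layer cake formula and \eqref{eq:contr},
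\[
\int_{D_1}|u|^p\,dx\le C\int_0^{L/3}p\,\tau^{p-1}\Big(\frac13-\frac\tau L\Big)^2d\tau\le\frac{C\,L^p}{3^pp^2}=\frac{C\,C_*R(u)}{3^pp^{3/2}}\to0.
\]
This contradicts \eqref{eq:mass} and completes the proof. \qed

\subsection{Proof of Theorem \ref{Th2}}

Let $c$ and $C$ be the constants from Proposition \ref{prop:asym}, and fix $k_0\ge4$ such that $c\,k_0^{1/3}>C$. For large $p$, assertions (i) and (iii) give $\overline\lambda_6<\beta_{k_0}$, while (ii) and (iv) give $\mu_2<\underline\lambda_7$. The remaining inequalities follow from Theorem \ref{Th1} and the equality $\beta_\infty=\mu_2$. Since a variational sequence is nondecreasing and satisfies $\lambda_6\le\overline\lambda_6$ and $\lambda_7\ge\underline\lambda_7$, none of its terms equals $\mu_2$. \qed

\begin{remark}
On the disk, $\mu_2^{1/p}(p)$ and $\tau_3^{1/p}(p)$ have the same limit $3$ as $p\to+\infty$, see \cite{BD}. The eigenfunction corresponding to $\tau_3(p)$ changes sign under the rotation by $\pi/3$, and hence it satisfies \eqref{eq:six}. Therefore, Step 4 above and Proposition \ref{prop:asym} (ii) separate these two eigenvalues: $\tau_3(p)\ge c\,p^{1/6}\mu_2(p)$ for all sufficiently large $p$.
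\end{remark}

\end{document}
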